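\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Example}[Thm]{Example}
\newtheorem{As}[Thm]{Assumption}
\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}\def\P{\mathbb P}
\def\M{\mathcal M}\def\D{\mathcal D}\def\td{\,\mathrm d}\def\e{\varepsilon}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{{\bf\Large On stable operators in the plane, a regularity theorem\\ and weak uniqueness}%
\footnote{{\em Keywords:} Stable operator, driver function, distortion, Isaacs equation, classical solution, measurable coefficients, martingale problem.\newline
{\em Subject Classification.} Primary: 35R09, 35B65; Secondary: 60G52, 60H10.}}
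\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-1.2cm}

\begin{quote}
{\small{\bf Abstract.} We prove nonlocal versions of two classical theorems on elliptic equations in the plane, for non-degenerate symmetric $\alpha$-stable operators whose L\'evy measures may be singular. The first is Nirenberg's theorem: for $\alpha\in[1,2)$, viscosity solutions of fully nonlinear equations with H\"older data are classical, without any convexity assumption. The second is Krylov's theorem: for $\alpha\in(0,2)$, the martingale problem is well posed when the coefficients are only measurable. We write the operator as the isotropic generator plus a driver, and find a Hilbert norm in which the driver is a strict contraction for all ellipticity constants. An explicit example shows that Nirenberg's theorem fails, for every $\alpha\in(1,2)$, if the kernels are only comparable to a stable kernel.}
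\end{quote}

\section{Introduction}
Elliptic equations in non-divergence form behave better in the plane than in higher dimensions. Nirenberg \cite{Ni} proved a $C^{2,\gamma}$ estimate for all uniformly elliptic equations $F(D^2u)=0$ in two variables, convex or not. Krylov \cite{Kr69} proved that a uniformly elliptic planar diffusion is determined in law by its coefficients, even if they are only measurable. The first result fails from dimension five on \cite{NTV}, and the second from dimension three on \cite{Na}. In this article we ask whether the two theorems survive when Brownian motion is replaced by a stable process. To our knowledge both questions have been open.

The classical planar estimates use that the Hessian is a $2\times2$ matrix whose determinant is a divergence. For stable operators the Hessian is replaced by the family of fractional derivatives in all directions, which is infinite-dimensional. We show that this family nevertheless satisfies an exact quadratic identity, and that the identity is strong enough for every non-degenerate operator.

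Our approach has a parallel in the work of Madan, Pistorius and Stadje \cite{MPS} on dynamic spectral risk measures. There a nonlinear generator is the sum of the generator of a reference L\'evy process and a {\em driver}, which accounts for a distortion of the L\'evy measure. The driver is the excess of a nonlinear expectation over the mean, and its Lipschitz constant in a Hilbert norm is obtained from its dual representation. We use a similar decomposition for the angular part of a stable L\'evy measure. In \cite{MPS} any finite Lipschitz constant suffices, whereas we need one below $1$. The new ingredient is a norm which achieves this (Propositions~\ref{contr} and~\ref{iso}). It is built from the Fourier coefficients of $|\sin\theta|^\alpha$, all of which are negative except the mean.

For nonlocal equations of order $\alpha$, regularity of class $C^{1,\gamma}$ with a small $\gamma$ was obtained in \cite{CS09}, and for rough kernels in \cite{Kv}. This gives classical solutions only if $\alpha<1+\gamma$. Estimates of order above $\alpha$ are known for concave or convex equations \cite{CS11,Se}; see \cite{FR} for an account of the theory. Theorem~\ref{main} gives such an estimate in the plane for all Isaacs equations built from non-degenerate symmetric stable operators of order $\alpha\ge1$. The question can also be asked for the class of \cite{CS09}, in which the kernels need not be homogeneous. Theorem~\ref{counter} shows that the answer is then negative.

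Known uniqueness theorems for such jump processes require continuous coefficients. For $\mathrm dX=\sigma(X_-)\,\mathrm dZ$ with $Z$ stable we mention \cite{BC}, where $Z$ has independent coordinates and $\sigma$ is continuous, and \cite{CZ}, where $Z$ is general and $\sigma$ is uniformly continuous. Kernels comparable to a stable one are treated in \cite{BT,Jin} under logarithmic or Dini conditions. For such kernels, maximum principles with $L^p$ data and Sobolev estimates can fail when the coefficients are rough \cite{DJK,JX,Ryu}; a positive result for a special family of homogeneous kernels is in \cite{GS}. Theorem~\ref{mp} removes all continuity assumptions for symmetric stable operators in the plane.

We use several classical ideas. Solving an equation by contraction around the Laplacian goes back to Cordes, Talenti and Campanato \cite{Ca,Co,Ta}, and the passage from $L^2$ to $L^p$ through the Beurling transform to Bojarski \cite{Bo}. The blow-up argument follows Serra \cite{Se} and Simon \cite{Si}. Building an operator around a prescribed singular function is the method of Nadirashvili and Vl\u adu\c t \cite{NV}. The auxiliary estimates of Section~\ref{sec:mp} adapt arguments of Krylov \cite{Kr80}, Stampacchia \cite{KS} and Krylov and Safonov \cite{KrSa}.
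\bigskip

{\bf Contents.} Section~\ref{sec:pre} introduces the operators and the notions of solution. In Section~\ref{sec:con} we prove that drivers are contractions, and in Section~\ref{sec:sol} we deduce solvability for measurable coefficients. Section~\ref{sec:reg} contains the regularity theorem and the counterexample. Weak uniqueness is the subject of Section~\ref{sec:mp}.

\section{Preliminaries}\label{sec:pre}
We fix $\alpha\in(0,2)$. Open discs in $\R^2$ are written $B_r(y)$, with $B_r=B_r(0)$. For non-integer $\beta>0$, $C^\beta(U)$ is the H\"older space of bounded functions and $[u]_{\beta;U}$ is its top-order seminorm; we omit $U$ when $U=\R^2$. By $u^\e$ we denote the mollification of $u$ at scale $\e$ with a non-negative compactly supported kernel.

We write $H^{s,q}$ for the Bessel potential spaces on $\R^2$ (see \cite{St}). If $s-2/q$ is positive and not an integer, then $H^{s,q}\subset C^{s-2/q}$ and its elements vanish at infinity. If $\alpha<1$, then $H^{\alpha,2}\subset L^{2/(1-\alpha)}$.

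\subsection{Stable operators and drivers}
Let $\T=\R/\pi\mathbb Z$ be the set of directions, $m$ its uniform probability measure, and $e_\theta=(\cos\theta,\sin\theta)$. Put
$$
\D_\theta u(x)=c_\alpha\int_0^\infty\big(u(x+re_\theta)+u(x-re_\theta)-2u(x)\big)\frac{\mathrm dr}{r^{1+\alpha}},
$$
where $c_\alpha$ is such that $\D_\theta$ has the symbol $-|\xi\cdot e_\theta|^\alpha$. We call $u$ {\em admissible} if it is continuous and $O(|x|^t)$ at infinity for some $t<\alpha$. If $u$ is also $C^\beta$ near $x$ for some $\beta>\alpha$, then $\D u(x):\theta\mapsto\D_\theta u(x)$ belongs to $C(\T)$. If $u\in C^\beta$, then $\D u^\e\to\D u$ uniformly.

The generators of the symmetric $\alpha$-stable processes in the plane are the operators $u\mapsto\mu(\D u)$, where $\mu$ is a finite measure on $\T$ and $\mu(z)=\int z\td\mu$. Our reference generator is
$$
Au:=m(\D u)=-c_0(-\Delta)^{\alpha/2}u,\qquad c_0:=\int_\T|\sin\theta|^\alpha m(\mathrm d\theta).
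$$
We fix $\lambda\in(0,c_0]$ and let $\M$ be the convex, weakly compact set of probability measures $\mu$ on $\T$ with
\begin{equation}\label{nondeg}
\int_\T|\sin(\theta-\varphi)|^\alpha\mu(\mathrm d\theta)\ge\lambda\qquad\text{for all }\varphi.
\end{equation}
Every probability measure other than a point mass satisfies \eqref{nondeg} for some $\lambda$. We set $\rho(z)=\max_{\mu\in\M}\mu(z)$.

\begin{Def}
A map $F:C(\T)\to\R$ is {\em elliptic} if
$$F(z)-F(z')\le\rho(z-z')\qquad\text{for all }z,z'\in C(\T).$$
Its {\em driver} is $g(z)=F(z)-m(z)$.
\end{Def}

\begin{Rem}\label{norm}
{\bf (i)} An elliptic map is monotone and satisfies $F(z+c)=F(z)+c$ for constants $c$. Averages of elliptic maps are elliptic, and so are finite-valued infima and suprema. Thus Isaacs operators $\inf_i\sup_j\{\mu_{ij}(\D u)+f_{ij}\}$ with $\mu_{ij}\in\M$ are included.

{\bf (ii)} It is no restriction that the measures have mass one. Suppose that $G(z)-G(z')\le\sup b\,\mu(z-z')$, with the supremum over $\mu\in\M$ and $b\in[\Lambda^{-1},\Lambda]$. The function $t\mapsto G(z-t)$ has slopes in $[-\Lambda,-\Lambda^{-1}]$, so it has a unique zero $F(z)$. Comparing $G$ at $z-F(z)$ and $z'-F(z')$ shows that $F$ is elliptic. As $F$ and $G$ have the same sign, they define the same equation.
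\end{Rem}

\begin{Example}\label{choq}
For a continuous non-decreasing map $\Psi$ of $[0,1]$ onto itself, consider the Choquet expectation
$$\mathsf C^\Psi(z)=\min z+\int_{\min z}^\infty\Psi(m(z>t))\td t .$$
If $\Psi=\Gamma$ is concave, this is the supremum of $\mu(z)$ over the probability measures $\mu\le\Gamma\circ m$ (see \cite[Section 3]{MPS}). These satisfy \eqref{nondeg} with
$$\lambda=\int_0^1\big(1-\Gamma(m(|\sin|^\alpha\le t))\big)\td t>0 .$$
Hence $\mathsf C^\Gamma$ is elliptic. So is $z\mapsto b\,\mathsf C^\Gamma(z)-(1-b)\,\mathsf C^\Gamma(-z)$ for $b\in[0,1]$, a Choquet expectation which in general is neither convex nor concave.
\end{Example}

\subsection{Viscosity solutions}
Let $U\subset\R^2$ be open, and let $F(x,z)$ be continuous on $U\times C(\T)$ and elliptic in $z$.

\begin{Def}\label{visc}
An admissible function $u$ is a {\em viscosity solution} of $F(x,\D u)=0$ in $U$ if the following holds for every $x\in U$ and every admissible $\phi$ that is $C^2$ near $x$:
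\begin{itemize}
\item[{\bf (i)}] if $u-\phi$ has a global maximum at $x$, then $F(x,\D\phi(x))\ge0$;
\item[{\bf (ii)}] if $u-\phi$ has a global minimum at $x$, then $F(x,\D\phi(x))\le0$.
\end{itemize}
\end{Def}

\begin{Rem}\label{test}
By monotonicity, admissible solutions in the sense of \cite{CS09} have these properties. Moreover, (i) and (ii) extend to $\phi$ that are only $C^\beta$ near $x$, with $\beta>\alpha$. Indeed, make the extremum strict by adding to $\phi$ a small multiple of $1-\exp(-|\cdot-x|^2)$, and then mollify $\phi$ near $x$. The new extremum points tend to $x$, and $\D\phi$ is approximated uniformly near $x$.
\end{Rem}

\subsection{Martingale problems}\label{sec:premp}
Let $x\mapsto\mu_x\in\M$ and $b:\R^2\to[\Lambda^{-1},\Lambda]$ be Borel maps, and put
\begin{equation}\label{L}
Lu(x)=b(x)\,\mu_x(\D u(x)).
\end{equation}
A {\em solution of the martingale problem} for $L$ is the law of a c\`adl\`ag process $X$ such that $u(X_t)-\int_0^tLu(X_s)\td s$ is a martingale for all $u\in C_c^\infty$. By approximation this then holds for all $u\in C^\beta$ with $\beta>\alpha$. Optional stopping with a rescaled bump function gives
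\begin{equation}\label{exit}
\P\Big(\sup_{s\le t}|X_s-X_0|\ge r\Big)\le Ct\,r^{-\alpha}.
\end{equation}
We use three standard facts.
\begin{itemize}
\item[{\bf (a)}] If $L$ maps $C_c^\infty$ to continuous functions, solutions exist for all initial laws (\cite[Theorem 4.5.4]{EK}; the bound \eqref{exit} excludes explosion).
\item[{\bf (b)}] If, for every initial law, all solutions have the same one-dimensional distributions, then solutions are unique \cite[Theorem 4.4.2]{EK}.
\item[{\bf (c)}] The time change by $\int_0^tb(X_s)\td s$ is a bijection between the solutions for $L$ and those for $L/b$, and it preserves the initial law \cite[Chapter 6]{EK}.
\end{itemize}

\section{Drivers as contractions}\label{sec:con}
\subsection{A Hilbert norm on functions of the direction}
\begin{Lemma}\label{fourier}
There are numbers $a_j=a_{-j}>0$, $j\in\mathbb Z\setminus\{0\}$, such that
\begin{equation}\label{sin}
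|\sin\theta|^\alpha=c_0\Big(1-\sum_{j\ne0}a_je^{2ij\theta}\Big),\qquad\sum_{j\neq0}a_j=1,
\end{equation}
and $\sum_ja_j|j|^t<\infty$ for $0<t<\alpha$.
\end{Lemma}
\begin{proof}
Since $0<\alpha/2<1$, the binomial series reads $(1-y)^{\alpha/2}=1-\sum_{n\ge1}b_ny^n$ on $[-1,1]$, with $b_n>0$ and $\sum b_n=1$. Therefore
$$|\sin\theta|^\alpha=2^{-\alpha/2}\Big(1-\sum_{n\ge1}b_n\cos^n2\theta\Big).$$
The Fourier coefficients of $\cos^n2\theta$ are non-negative and sum to one, and those of $e^{\pm2in\theta}$ are positive. This gives the expansion in \eqref{sin} with positive summable $a_j$. Taking $\theta=0$ gives $\sum a_j=1$. For the last claim, integrate $\sum_ja_j(1-\cos2j\theta)=|\sin\theta|^\alpha/c_0$ against $\theta^{-1-t}\td\theta$ over $(0,\infty)$.
\end{proof}

\begin{Def}
For $z\in C(\T)$ with Fourier coefficients $z_j=\int z\,e^{-2ij\theta}m(\mathrm d\theta)$ we set
$$|z|_*^2=\sum_{j\ne0}\frac{|z_j|^2}{a_j}.$$
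By $\mathcal H$ we denote the Hilbert space of all $z$ with $|z|_*<\infty$, with squared norm $m(z)^2+|z|_*^2$.
\end{Def}
The Cauchy--Schwarz inequality gives $\sum_{j\ne0}|z_j|\le|z|_*$, so $\mathcal H$ embeds continuously in $C(\T)$.

\begin{Prop}\label{contr}
Let $k=(1-\lambda/c_0)^{1/2}<1$. For $\mu\in\M$ and $z\in\mathcal H$,
\begin{equation}\label{dual}
|\mu(z)-m(z)|\le k|z|_*.
\end{equation}
Consequently the driver of any elliptic map satisfies $|g(z)-g(z')|\le k|z-z'|_*$ on $\mathcal H$.
\end{Prop}
\begin{proof}
Put $\mu_j=\int e^{2ij\theta}\mu(\mathrm d\theta)$. By \eqref{sin} and \eqref{nondeg},
\begin{equation}\label{det}
\sum_{j\ne0}a_j|\mu_j|^2=1-\frac1{c_0}\iint|\sin(\theta-\varphi)|^\alpha\mu(\mathrm d\theta)\mu(\mathrm d\varphi)\le k^2.
\end{equation}
As $\mu(z)-m(z)=\sum_{j\ne0}z_j\mu_j$, the Cauchy--Schwarz inequality yields \eqref{dual}. The second claim follows from $g(z)-g(z')\le\max_{\mu\in\M}(\mu-m)(z-z')$.
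\end{proof}

\subsection{Integral estimates}
For $t\in[0,1]$ we define $q(t)\in[2,4]$ by $1/q(t)=1/2-t/4$.

\begin{Prop}\label{iso}
For every Schwartz function $u$,
\begin{equation}\label{isom}
\int_{\R^2}|\D u(x)|_*^2\td x=\int_{\R^2}|Au(x)|^2\td x .
\end{equation}
Moreover, there is an increasing function $N$ on $[0,\alpha/4)$ with $N(0+)=N(0)=1$ such that
\begin{equation}\label{Lq}
\big\||\D u|_*\big\|_{q(t)}\le N(t)\|Au\|_{q(t)}.
\end{equation}
\end{Prop}

\begin{Rem}
For $\alpha=2$ only the weights $a_{\pm1}=1/2$ remain. Then \eqref{isom} is the identity $\int\det D^2u=0$, and the double integral in \eqref{det} is twice the determinant of the diffusion matrix $\int e_\theta\otimes e_\theta\,\mu(\mathrm d\theta)$.
\end{Rem}

\begin{proof}[Proof of Proposition~\ref{iso}]
Write $\xi=|\xi|e_{\varphi+\pi/2}$, so that $\xi\cdot e_\theta=|\xi|\sin(\theta-\varphi)$. Let $\mathcal B$ be the Fourier multiplier with symbol $e^{-2i\varphi}$, which up to sign is the Beurling transform. By \eqref{sin},
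$$
\D_\theta u=Au-\sum_{j\ne0}a_je^{2ij\theta}\mathcal B^jAu,
\qquad\text{so}\qquad
|\D u|_*^2=\sum_{j\ne0}a_j|\mathcal B^jAu|^2 .
$$
Since $\mathcal B$ is unitary on $L^2$ and $\sum a_j=1$, we obtain \eqref{isom}.

By Mikhlin's multiplier theorem, $\mathcal B^j$ has norm at most $C_1j^2$ on $L^4$, for an absolute constant $C_1>1$. By interpolation its norm on $L^{q(t)}$ is at most $(C_1j^2)^t$. The triangle inequality in $L^{q(t)/2}$ gives \eqref{Lq} with $N(t)^2=\sum a_j(C_1j^2)^{2t}$. By Lemma~\ref{fourier} this is finite for $t<\alpha/4$ and tends to $1$ as $t\downarrow0$.
\end{proof}

For the rest of the paper we fix $t_0\in(0,\alpha/4)$ and put
$$p=q(t_0)>2,\qquad\gamma_0=1-2/p,\qquad k'=2^{t_0}N(t_0)\,k .$$
We take $t_0$ so small that $k'<1$ and $(\alpha,\alpha+\gamma_0]$ contains no integer. These numbers depend only on $\alpha$ and $\lambda$.

For $q\in[2,p]$ the map $\D$ extends to a bounded operator from $H^{\alpha,q}$ to $L^q(\R^2;\mathcal H)$. By mollification, the extension agrees with the pointwise definition on $H^{\alpha,q}\cap C^\beta$ for $\beta>\alpha$.

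\begin{Cor}\label{apriori}
Let $q\in[2,p]$, and write $h_w(x)=\min_{\mu\in\M}|\mu(\D w(x))|$.

{\bf (i)} For $w\in H^{\alpha,q}$ we have $\|Aw\|_q\le(1-k')^{-1}\|h_w\|_q$.

{\bf (ii)} Fix $\zeta\in C_c^\infty(B_2)$ with $\zeta=1$ on $B_1$. If $\alpha\ge1$, fix $t\in(\alpha-1,1)$ and put $\langle w\rangle=|w(0)|+[w]_t$. If $\alpha<1$, put $\langle w\rangle=\sup_x|w(x)|(1+|x|)^{-\alpha/2}$. Then every $w\in C^\beta_{\rm loc}$ with $\beta>\alpha$ and $\langle w\rangle<\infty$ satisfies
$$\|\zeta w\|_{H^{\alpha,q}}\le C\big(\langle w\rangle+\|h_w\|_{L^q(B_2)}\big).$$
\end{Cor}
\begin{proof}
(i) By \eqref{dual}, $|Aw|\le h_w+k|\D w|_*$ almost everywhere. Take norms and use \eqref{Lq}.

(ii) The commutator $E_\theta=\D_\theta(\zeta w)-\zeta\D_\theta w$ equals
$$
E_\theta(x)=c_\alpha\int_0^\infty\sum_\pm\big(\zeta(x\pm re_\theta)-\zeta(x)\big)w(x\pm re_\theta)\frac{\mathrm dr}{r^{1+\alpha}} .
$$
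We claim that $|E_\theta(x)|\le C\langle w\rangle(1+|x|)^{-1-\alpha}$. For $|x|>3$ this holds because only points of $B_2$ contribute. For $|x|\le3$ and $\alpha<1$, the sum is at most $C\langle w\rangle\min(r,1)(1+r)^{\alpha/2}$. For $|x|\le3$ and $\alpha\ge1$, subtract $w(x)\D_\theta\zeta(x)$; the remaining sum is at most $C\langle w\rangle\min(r,1)r^t$. In both cases the integral converges, which proves the claim.

Now $\zeta w\in H^{\alpha,q}$ and $h_{\zeta w}\le|\zeta|h_w+\sup_\theta|E_\theta|$, so (ii) follows from (i).
\end{proof}

\section{Equations with measurable coefficients}\label{sec:sol}
For $\kappa>0$ we consider the equation
\begin{equation}\label{res}
\kappa u-F(x,\D u)=f\qquad\text{in }\R^2,
\end{equation}
where $F(x,z)$ is measurable in $x$ and elliptic in $z$. We call $F$ {\em regular} if it is Lipschitz in $x$ uniformly in $z$ and if, for $x$ outside a compact set, it does not depend on $x$ and vanishes at $z=0$.

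\begin{Thm}\label{solv}
{\bf (i)} Let $q\in[2,p]$ and $f,F(\cdot,0)\in L^q$. Then \eqref{res} has a unique solution $u\in H^{\alpha,q}$. If $u'$ is the solution for $f'$, then
\begin{equation}\label{stab}
\|u-u'\|_{H^{\alpha,q}}\le C(\alpha,\lambda,\kappa,q)\|f-f'\|_q .
\end{equation}
If the hypotheses hold for two values of $q$, the two solutions coincide.

{\bf (ii)} If $F$ is regular and $f\in W^{1,p}$, then $u\in H^{1+\alpha,p}\subset C^{\alpha+\gamma_0}$ and \eqref{res} holds at every point. If $u'$ is the solution for another such pair $(F',f')$, then
\begin{equation}\label{max}
\kappa\sup(u-u')^+\le\sup(f-f')^++\sup_{x,z}|F(x,z)-F'(x,z)| .
\end{equation}
\end{Thm}
\begin{proof}
(i) The resolvent $R=(\kappa-A)^{-1}$ is an isomorphism from $L^q$ onto $H^{\alpha,q}$. The operator $AR=\kappa R-I$ has norm at most $1$ on $L^2$. Its norm on $L^4$ is at most $2$, since $\kappa R$ is convolution with a probability measure. So its norm on $L^q$ is at most $2^{t_0}$.

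Let $g(x,\cdot)$ be the driver of $F(x,\cdot)$. With $u=Rv$, equation \eqref{res} becomes
$$v=f+g(x,\D Rv).$$
By Propositions~\ref{contr} and~\ref{iso}, the right-hand side is a contraction of $L^q$ with constant $k'$. This gives existence, uniqueness and \eqref{stab}. The iterates started from $0$ do not depend on $q$, which gives the last claim.

(ii) The translate $u(\cdot+h)$ solves \eqref{res} with a right-hand side that differs from $f$ by $O(|h|)$ in $L^p$. By \eqref{stab}, the difference quotients of $u$ are bounded in $H^{\alpha,p}$. Hence $u\in H^{1+\alpha,p}$, and all terms in \eqref{res} are continuous. A positive supremum of $u-u'$ is attained, since both functions vanish at infinity. At that point $\D u\le\D u'$, and \eqref{max} follows from monotonicity.
\end{proof}

\section{Regularity theorem}\label{sec:reg}
In this section $\alpha\in[1,2)$. We fix $\gamma\in(0,\gamma_0)$ and write $\beta=\alpha+\gamma\in(1,2)$.

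\begin{As}\label{AsF}
The map $F:B_1\times C(\T)\to\R$ is elliptic in its second variable and, for some $K\ge0$ and all $x,x',z$,
$$|F(x,0)|\le K,\qquad|F(x,z)-F(x',z)|\le K|x-x'|^\gamma .$$
\end{As}

\begin{Thm}\label{main}
Let Assumption~\ref{AsF} hold, and let $u\in C^\gamma(\R^2)$ be a viscosity solution of $F(x,\D u)=0$ in $B_1$. Then
$$\|u\|_{C^{\alpha+\gamma}(B_{1/2})}\le C\big(\|u\|_{C^\gamma(\R^2)}+K\big),$$
where $C$ depends only on $\alpha$, $\lambda$ and $\gamma$. The equation holds at every point of $B_{1/2}$.
\end{Thm}

\begin{Rem}
{\bf (i)} The theorem covers the Isaacs equations of Remark~\ref{norm} with $f_{ij}$ bounded in $C^\gamma(B_1)$, and the Choquet operators of Example~\ref{choq}. The measures $\mu_{ij}$ may be purely atomic.

{\bf (ii)} The hypothesis $u\in C^\gamma(\R^2)$ cannot be weakened to boundedness, even for linear equations \cite{RS}.
\end{Rem}

We first prove an a priori estimate. It uses the equation only through the inequality
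\begin{equation}\label{two}
\rho\big(\D v(x)-\D v(x')\big)\ge-K|x-x'|^\gamma,
\end{equation}
which every classical solution $v$ satisfies by ellipticity.

\begin{Lemma}\label{blow}
For each $\delta>0$ there is $C_\delta$ such that every $v\in C^\beta$ which satisfies \eqref{two} for $x,x'\in B_1$ obeys
$$[v]_{\beta;B_{1/2}}\le\delta[v]_\beta+C_\delta\big(K+\|\nabla v\|_{L^\infty(B_1)}\big).$$
\end{Lemma}
\begin{proof}
Suppose not. Then there are $v_n$ and $K_n$ with
$$[v_n]_\beta=1,\qquad[v_n]_{\beta;B_{1/2}}>\delta,\qquad K_n+\|\nabla v_n\|_{L^\infty(B_1)}\to0 .$$
Choose $x_n,y_n\in B_{1/2}$ with $|\nabla v_n(x_n)-\nabla v_n(y_n)|>\delta r_n^{\beta-1}$, where $r_n=|x_n-y_n|$. Then $r_n\to0$. The functions
$$V_n(x)=r_n^{-\beta}\big(v_n(x_n+r_nx)-v_n(x_n)-r_n\nabla v_n(x_n)\cdot x\big)$$
have $[V_n]_\beta=1$ and vanish to first order at $0$. A subsequence converges in $C^1_{\rm loc}$ to a function $V$ with $[V]_\beta\le1$, $\nabla V(0)=0$ and $|\nabla V(e)|\ge\delta$ for some unit vector $e$.

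Fix $h\in\R^2$, and put $w_n=V_n(\cdot+h)-V_n$ and $w=V(\cdot+h)-V$. We have $[w_n]_\beta\le2$ and $[w_n]_{\beta-1}\le|h|$, and the same bounds hold for $w$. Since $\beta-1<\alpha<\beta$, dominated convergence gives $\D w_n(x)\to\D w(x)$ in $C(\T)$ for each $x$. By \eqref{two}, $\rho(\pm\D w_n(x))\ge-K_n|h|^\gamma$ for large $n$. Hence $\rho(\pm\D w(x))\ge0$. As $\M$ is convex, some $\mu\in\M$ has $\mu(\D w(x))=0$. Thus $h_w\equiv0$.

Apply Corollary~\ref{apriori}(ii), with $q=p$ and $t=\beta-1$, to $R^{1-\beta}(w(R\,\cdot)-w(0))$. With $s=\alpha-2/p=\alpha-1+\gamma_0\in(0,1)$, the embedding $H^{\alpha,p}\subset C^s$ yields
$$[w]_{s;B_R}\le C|h|R^{\beta-1-s}=C|h|R^{\gamma-\gamma_0}.$$
Letting $R\to\infty$ shows that $w$ is constant. Since $h$ was arbitrary, $\nabla V$ is constant, a contradiction.
\end{proof}

Fix $\chi\in C_c^\infty(B_3)$ with $\chi=1$ on $B_2$. For $x\in B_1$, only $r\ge1$ contributes to $\D((1-\chi)v)(x)$. Therefore
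\begin{equation}\label{tail}
\|\D((1-\chi)v)\|_{C^\gamma(B_1;C(\T))}\le C\|v\|_{C^\gamma}.
\end{equation}

\begin{Lemma}\label{schauder}
If $v\in C^\beta$ satisfies \eqref{two} for $x,x'\in B_{3/4}$, then $\|v\|_{C^\beta(B_{1/2})}\le C(\|v\|_{C^\gamma}+K)$.
\end{Lemma}
\begin{proof}
We may assume $\|v\|_{C^\gamma}+K\le1$. Let $B_{4r}(y)\subset B_{3/4}$. By \eqref{tail}, the function $\chi\,v(y+r\,\cdot)$ satisfies \eqref{two} on $B_1$ with a constant $C$ in place of $K$. Lemma~\ref{blow} and the interpolation inequalities for H\"older norms give, for every $\delta>0$,
\begin{equation}\label{abs}
r^\beta[v]_{\beta;B_{r/2}(y)}\le\delta\,r^\beta[v]_{\beta;B_{4r}(y)}+C_\delta .
\end{equation}
Let $S<\infty$ be the supremum of $r^\beta[v]_{\beta;B_r(y)}$ over the discs with $B_{2r}(y)\subset B_{3/4}$. Cover such a disc $B_r(y)$ by a bounded number of discs of radius $r/16$ with centres in it. Apply \eqref{abs} to each of them, with $r/8$ in place of $r$. This gives $S\le C\delta S+CC_\delta$, so $S\le C$ once $\delta$ is small. The claim follows by covering and interpolation.
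\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We approximate $u$ uniformly by functions to which Lemma~\ref{schauder} applies.

{\em Step 1: reductions.} Replacing $u$ by $u/c$ and $F(x,z)$ by $F(x,cz)/c$, we may assume $\|u\|_{C^\gamma}+K\le1$. Next replace $u$ by $\chi u$ and $F(x,z)$ by $F(x,z+\D((1-\chi)u)(x))$. By \eqref{tail} the hypotheses persist, with a constant $C$ in place of $1$, and now $u$ has compact support.

Take $\psi\in C_c^\infty(B_1)$ with $0\le\psi\le1$ and $\psi=1$ on $B_{7/8}$, and replace $F$ by
$$\psi(x)F(x,z)+(1-\psi(x))\big(F(0,z)-F(0,0)\big).$$
The new $F$ satisfies Assumption~\ref{AsF} on all of $\R^2$, and $u$ solves the equation in $B_{7/8}$. The mollification $F^\e$ of $F$ in $x$ is regular, and $|F^\e-F|+|u^\e-u|\le C\e^\gamma$.

{\em Step 2: a penalised equation.} Take $\eta\in C_c^\infty(B_{7/8})$ with $\eta\ge0$ and $\eta=1$ on $B_{3/4}$. For a function $v$, let $Qv$ be the pointwise median of $u^\e-\eta$, $v$ and $u^\e+\eta$. Write $\omega_v(h)=\|v(\cdot+h)-v\|_\infty$ and
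$$\omega(h)=\omega_{u^\e}(h)+\omega_\eta(h)+\sup_{x,z}|F^\e(x+h,z)-F^\e(x,z)| .$$
Then $\omega(h)\le\min(C_\e|h|,C|h|^\gamma)$. Let $\mathcal X$ be the set of bounded functions $v$ with $\omega_v\le\omega$. It is complete in the uniform norm.

Fix $n\ge1$. For $v\in\mathcal X$ the function $Qv$ has compact support and satisfies $\omega_{Qv}\le\omega$, so it lies in $W^{1,p}$. Theorem~\ref{solv} provides a solution $\tilde v\in H^{1+\alpha,p}$ of
$$(n+1)\tilde v-F^\e(x,\D\tilde v)=u^\e+nQv .$$
Applying \eqref{max} to $\tilde v$ and its translates gives $(n+1)\omega_{\tilde v}\le\omega+n\omega$, so $\tilde v\in\mathcal X$. By \eqref{max} again, $v\mapsto\tilde v$ is a contraction with constant $n/(n+1)$. Its fixed point $v$ lies in $C^{\alpha+\gamma_0}$, vanishes at infinity, and satisfies
\begin{equation}\label{pen}
F^\e(x,\D v)=v-u^\e+n(v-Qv),\qquad[v]_\gamma\le C,
\end{equation}
with $C$ independent of $\e$ and $n$. Note that $v-Qv$ vanishes where $|v-u^\e|\le\eta$, and elsewhere has the sign of $v-u^\e$.

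{\em Step 3: convergence.} At a positive maximum of $v-u^\e-\eta$, monotonicity and \eqref{pen} give
$$n(v-u^\e-\eta)\le F^\e(x,\D(u^\e+\eta))\le C_\e .$$
The same argument applies from below. We may thus choose $n=n(\e)$ so that $|v-u^\e|\le\eta+\e^\gamma$.

Suppose that $v-u$ has a positive maximum at $x$. If $x\notin B_{7/8}$, then $\eta(x)=0$ and the maximum is at most $C\e^\gamma$. If $x\in B_{7/8}$, then $F(x,\D v(x))\le0$ by Remark~\ref{test}, and \eqref{pen} gives $v(x)-u^\e(x)\le C\e^\gamma$. Arguing likewise for $u-v$, we obtain $\|v-u\|_\infty\le C\e^\gamma$.

For small $\e$ it follows that $Qv=v$ on $B_{3/4}$, so that $F^\e(x,\D v)=v-u^\e$ there. Hence $v$ satisfies \eqref{two} on $B_{3/4}$ with a constant independent of $\e$. Lemma~\ref{schauder} gives $\|v\|_{C^\beta(B_{1/2})}\le C$, and we let $\e\downarrow0$. Finally, by Remark~\ref{test}, $u$ is itself a test function at each point of $B_{1/2}$, so the equation holds there.
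\end{proof}

\subsection{Kernels that are not homogeneous}
So far only the angular part of the L\'evy measure was distorted. We now allow distortions of the whole measure $\nu(\mathrm dy)=|y|^{-2-\alpha}\td y$. For $\Lambda\ge1$ and $z\in L^1(\nu)$ put
$$M_\Lambda(z)=\int z\td\nu+(\Lambda-1)\int z^+\td\nu=\sup_{1\le a\le\Lambda}\int z\,a\td\nu .$$
The second term has the form of a spectral driver of \cite{MPS}, with a linear distortion. Write $\delta u(x,y)=u(x+y)+u(x-y)-2u(x)$. Then $M_\Lambda(\delta u(x,\cdot))$ is, up to normalisation, the maximal operator of \cite{CS09}. Viscosity solutions are understood as in Definition~\ref{visc}.

\begin{Thm}\label{counter}
Let $1<s<\alpha<2$, and let $u(re_\varphi)=r^s\cos3\varphi$. There are $\Lambda\ge1$ and $F:L^1(\nu)\to\R$, with $F(0)=0$ and $F(z)-F(z')\le M_\Lambda(z-z')$, such that $u$ is a viscosity solution of $F(\delta u(x,\cdot))=0$ in $\R^2$. The function $u$ is not of class $C^{s'}$ near $0$ for any $s'>s$.
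\end{Thm}
\begin{proof}
The last claim follows from homogeneity. Put $z_x=\delta u(x,\cdot)$. As $u$ is odd, $z_0=0$. Locally uniformly in $x\ne0$, both $z_x(y)$ and its $x$-gradient are $O(\min(|y|^2,|y|^{s-1}))$. So $x\mapsto z_x$ is a $C^1$ map from $\R^2\setminus\{0\}$ to $L^1(\nu)$. By scaling, $\|z_x\|_{L^1(\nu)}\le C|x|^{s-\alpha}$.

Let $z$ be either $z_x-z_{x'}$ with $h=x-x'\ne0$, or $\delta(h\cdot\nabla u)(x,\cdot)$ with $x,h\ne0$. Write $h=|h|e_\psi$. Since $\nabla u$ is even,
\begin{align*}
\lim_{r\to\infty}r^{1-s}z(re_\varphi)&=2h\cdot\nabla u(e_\varphi)\\
&=|h|\big((s+3)\cos(2\varphi+\psi)+(s-3)\cos(4\varphi-\psi)\big).
\end{align*}
This function of $\varphi$ is non-zero and has mean zero. Hence the continuous function $z$ takes both signs, and
$$J(z):=\frac{\min(\int z^+\td\nu,\int z^-\td\nu)}{\int|z|\td\nu}>0 .$$
The functional $J$ is continuous on $L^1(\nu)\setminus\{0\}$. It is invariant under dilations of $y$ and under multiplication by non-zero constants.

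We claim that $\inf_{x\ne x'}J(z_x-z_{x'})>0$. Take a minimising sequence $(x_n,x_n')$. By symmetry and scaling we may assume that $|x_n|=1$, and that $x_n'=0$ or $|x_n'|\ge1$. Along a subsequence $x_n\to x$, and one of the following holds in $L^1(\nu)$.
\begin{itemize}
\item $x_n'=0$ or $|x_n'|\to\infty$. Then $z_{x_n}-z_{x_n'}\to z_x=z_x-z_0$, because $s<\alpha$.
\item $x_n'\to x'\notin\{0,x\}$. Then $z_{x_n}-z_{x_n'}\to z_x-z_{x'}$.
\item $x_n'\to x$ and $(x_n-x_n')/|x_n-x_n'|\to h$. Then $(z_{x_n}-z_{x_n'})/|x_n-x_n'|\to\delta(h\cdot\nabla u)(x,\cdot)$.
\end{itemize}
In each case $J$ is positive at the limit, which proves the claim.

For large $\Lambda$ we therefore have $M_\Lambda(z_x-z_{x'})\ge0$ for all $x,x'$. Define
$$F(z)=\inf_{x'\in\R^2}M_\Lambda(z-z_{x'}).$$
Then $F(z_x)=0$ for every $x$, including $x=0$. As $M_\Lambda$ is subadditive, $F$ is finite and $F(z)-F(z')\le M_\Lambda(z-z')$. In particular $F$ is monotone. If $u-\phi$ has a global maximum at $x$, then $\delta\phi(x,\cdot)\ge z_x$, so $F(\delta\phi(x,\cdot))\ge0$. Minima are treated in the same way.
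\end{proof}

\section{Weak uniqueness}\label{sec:mp}
We return to the full range $\alpha\in(0,2)$, and to the linear operators \eqref{L}.

\begin{Thm}\label{mp}
Let $x\mapsto\mu_x\in\M$ and $b:\R^2\to[\Lambda^{-1},\Lambda]$ be Borel. For every initial law, the martingale problem for $L$ has exactly one solution.
\end{Thm}

\begin{Example}
Let $Z$ be a symmetric $\alpha$-stable process in $\R^2$ that is not confined to a line. Let $\sigma$ be a Borel field of $2\times2$ matrices with $\sigma$ and $\sigma^{-1}$ bounded. If $\Phi$ is the characteristic exponent of $Z$, then $\Phi(\sigma(x)^\intercal\xi)$ is a symmetric stable exponent which is comparable to $|\xi|^\alpha$ uniformly in $x$. So the generator of $\mathrm dX_t=\sigma(X_{t-})\td Z_t$ has the form \eqref{L}, and uniqueness in law holds for this equation.
\end{Example}

By Section~\ref{sec:premp}(c) we assume from now on that $b\equiv1$. This class of operators is invariant under translations and under the scaling $X_t\mapsto r^{-1}X_{r^\alpha t}$. For a solution $X$ and $\kappa>0$ we write
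$$U_\kappa f=\E\int_0^\infty e^{-\kappa t}f(X_t)\td t .$$
Let $\bar q=p$ if $\alpha\ge1$, and $\bar q=4/\alpha$ if $\alpha<1$. We first bound $U_\kappa$ by the worst case over all choices of the L\'evy measure.

\begin{Lemma}\label{krylov}
There is $C=C(\alpha,\lambda,\kappa)$ such that, for every solution and every Borel function $f\ge0$,
\begin{equation}\label{K1}
U_\kappa f\le C(\|f\|_2+\|f\|_{\bar q}).
\end{equation}
If $X_0$ has a density $\ell\in L^2$, then $U_\kappa f\le C\|\ell\|_2\|f\|_2$, and
\begin{equation}\label{dyn}
\E\,w(X_0)=U_\kappa(\kappa w-Lw)\qquad\text{for all }w\in H^{\alpha,2}.
\end{equation}
\end{Lemma}
\begin{proof}
Since $U_\kappa$ is a finite Borel measure, it suffices to prove the bounds for $0\le f\in C_c^\infty$. By Theorem~\ref{solv}, the equation $\kappa u-\rho(\D u)=f$ has a classical solution $u\in H^{\alpha,2}\cap H^{1+\alpha,p}$. We have $\kappa u-Lu\ge f$ everywhere, so $U_\kappa f\le\E\,u(X_0)$. As $\|u\|_2\le C\|f\|_2$, the second bound follows. It allows us to pass from $w^\e$ to $w$ in \eqref{dyn}.

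For \eqref{K1} we assume $\|f\|_2+\|f\|_{\bar q}\le1$ and show that $u\le C$. If $\alpha\ge1$, this follows from \eqref{stab} and $H^{\alpha,p}\subset L^\infty$.

Let $\alpha<1$, and let $V(t)$ be the area of $\{u>t\}$, so that $V(1)\le C$. Given $t>s\ge1$, put $c=(s+t)/2$. Take a Lipschitz function $\psi:\R\to[0,1]$ which vanishes below $s$ and equals $1$ above $c$. Since $f\psi(u)\in W^{1,p}\cap L^2$, the equation $\kappa v-\rho(\D v)=f\psi(u)$ has a classical solution, and $v\ge0$ by \eqref{max}.

We have $u-v\le c$. Otherwise $\psi(u)=1$ at a maximum point of $u-v$, where the two equations then give $\kappa(u-v)\le0$. By the Sobolev and H\"older inequalities,
$$
\frac{t-s}2\,V(t)^{\frac12-\frac\alpha2}\le\|v\|_{2/(1-\alpha)}\le C\|f\psi(u)\|_2\le C\,V(s)^{\frac12-\frac\alpha4}.
$$
The exponent on the right is the larger one. Stampacchia's iteration \cite[Lemma II.B.1]{KS} therefore gives $V(C)=0$ for some $C=C(\alpha,\lambda,\kappa)$.
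\end{proof}

For $\alpha<1$, elements of $H^{\alpha,p}$ need not be continuous, and we need one more lemma.

\begin{Lemma}\label{cont}
Let $\alpha<1$. If $u\in H^{\alpha,2}$ and both $u$ and $Lu$ are bounded, then $u$ has a continuous version.
\end{Lemma}
\begin{proof}
Oscillations are understood in the essential sense. We claim that there are $\e\in(0,\alpha/2]$ and $\delta\in(0,1/4]$, depending only on $\alpha$ and $\lambda$, such that for every $L$ in the class and every bounded $w\in H^{\alpha,2}$,
\begin{equation}\label{osc}
\osc_{B_R}w\le R^\e\ \text{ for all }R\ge1\ \text{ and }\ |Lw|\le\delta
\quad\Longrightarrow\quad\osc_{B_1}w\le1-\delta .
\end{equation}
The constants in Steps 1 and 2 do not depend on $\e$ and $\delta$.

{\em Step 1: a set on which $w$ is nearly constant.} Apply Corollary~\ref{apriori}(ii), with $q=2$, to mollifications of $w$ minus its mean over $B_1$. In the limit we obtain
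$$\iint_{B_1\times B_1}\frac{|w(x)-w(x')|^2}{|x-x'|^{2+2\alpha}}\td x\td x'\le C .$$
For small $r$, the disc $B_1$ contains at least $cr^{-2}$ disjoint discs of radius $r$. On one of them, say $B=B_r(y)$, the double integral is at most $Cr^2$. So the variance of $w$ on $B$ is at most $Cr^{2\alpha}$. Let $S$ be the set of points of $B$ at which $w$ is within $1/4$ of its mean over $B$. Then $|B\setminus S|\le Cr^{2\alpha}|B|$.

{\em Step 2: every solution started in $B_1$ visits $S$.} Consider first a solution started in the closure of $B_{r/2}(y)$, over the time interval $[0,r^\alpha]$. By \eqref{exit}, its expected time in $B$ is at least $cr^\alpha$. By \eqref{K1} and scaling, its expected time in $B\setminus S$ is at most $Cr^{\alpha+2\alpha/\bar q}$. We fix $r=r(\alpha,\lambda)$ so small that its expected time in $S$ is at least $cr^\alpha/2$.

Next let $\phi(x)=\exp(-n|x-y|^2)$. We have
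$$\phi(x+h)+\phi(x-h)-2\phi(x)=2\phi(x)\big(e^{-n|h|^2}\cosh(2n\,h\cdot(x-y))-1\big).$$
Thus $\D_\theta\phi\ge-Cn^{\alpha/2}\phi$ for all $\theta$. Suppose that $|x-y|\ge r/2$, and put $d=(\lambda/2)^{1/\alpha}r/2$. By \eqref{nondeg}, the directions with $|e_\theta\cdot(x-y)|\ge d$ have $\mu_x$-measure at least $\lambda/2$. For these directions and large $n$, the range $d/2\le|h|\le d$ contributes at least $ce^{nd^2/2}\phi(x)$ to $\D_\theta\phi(x)$. So we can fix $n=n(\alpha,\lambda)$ such that $L\phi\ge\phi$ outside $B_{r/2}(y)$.

Let $X$ be a solution started in $B_1$, and let $T$ be its entrance time into the closure of $B_{r/2}(y)$. Optional stopping gives $\E\,e^{-T}\ge\E\,\phi(X_0)\ge e^{-4n}$. The process $X_{T+\cdot}$, under the probability with density proportional to $e^{-T}$, is again a solution. Hence $U_1\mathbf 1_S\ge c_1$ for some $c_1=c_1(\alpha,\lambda)\in(0,1]$.

{\em Step 3: proof of \eqref{osc}.} Let $X$ and $X'$ be solutions whose initial laws have bounded densities supported in $B_1$. They exist by the first part of the proof of Theorem~\ref{mp}, which uses only Lemma~\ref{krylov}. Let $Y$ and $Y'$ be independent, with the corresponding probability measures $U_1$ as their laws. These laws are absolutely continuous.

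Put $R=\max(1,|Y|,|Y'|)$. Almost surely $w(Y)-w(Y')\le R^\e$. With probability at least $c_1^2$ both points lie in $S$, and then the difference is at most $1/2$. By \eqref{dyn},
$$\E\,w(X_0)-\E\,w(X_0')\le\E\,R^\e-c_1^2/2+2\delta .$$
Take $\delta=c_1^2/8$. By \eqref{exit} we have $\P(R>t)\le Ct^{-\alpha}$, so we can fix $\e$ such that $\E\,R^\e\le1+\delta$. The right-hand side is then at most $1-\delta$. Taking the supremum over the two densities proves \eqref{osc}.

{\em Step 4: conclusion.} We may assume $|u|\le1$ and $|Lu|\le1$. For $r_0\in(0,1)$ let $K<\infty$ be the supremum of $r^{-\e}\osc_{B_r(y)}u$ over $y\in\R^2$ and $r\ge r_0$. Suppose that $K>1/\delta$. For $r\ge1$ the quotient is at most $2\le(1-\delta)K$. For $r_0\le r<1$ it is at most $(1-\delta)K$, by \eqref{osc} applied to $u(y+r\,\cdot)/(Kr^\e)$. This contradicts the definition of $K$. So $K\le1/\delta$ for every $r_0$, and $u$ has a H\"older continuous version.
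\end{proof}

\begin{proof}[Proof of Theorem~\ref{mp}]
{\em Existence.} Let $L^n$ be obtained by mollifying $\mu_x$ in $x$ at scale $1/n$. The mollified measures lie in $\M$. By Section~\ref{sec:premp}(a) there is a solution $\P^n$ for $L^n$ with the given initial law. The bound \eqref{exit} holds uniformly in $n$, also after stopping times. By Aldous' criterion a subsequence converges weakly to a law $\P$, and $\P$ inherits \eqref{K1}.

Let $u\in C_c^\infty$. The map $x\mapsto\D u(x)\in C(\T)$ is uniformly continuous and $O(|x|^{-1-\alpha})$. Hence $L^nu-(Lu)^{1/n}\to0$ uniformly, and $L^nu\to Lu$ in $L^2\cap L^{\bar q}$. In the martingale identity under $\P^n$, replace $L^nu$ by the bounded continuous function $L^ju$. By \eqref{K1}, the error tends to zero as $j,n\to\infty$. Letting first $n\to\infty$ and then $j\to\infty$ shows that $\P$ is a solution for $L$.

{\em Uniqueness.} Fix $\kappa>0$ and $f\in C_c^\infty$. By Theorem~\ref{solv}(i) there is $u\in H^{\alpha,2}\cap H^{\alpha,p}$ with $\kappa u-Lu=f$ almost everywhere. We show that $u$ has a bounded continuous version, and that every solution satisfies
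\begin{equation}\label{rep}
U_\kappa f=\E\,u(X_0).
\end{equation}
If $\alpha\ge1$, then $u^\e\to u$ uniformly and $Lu^\e\to Lu$ in $L^2\cap L^p$. So \eqref{rep} follows from the martingale property for $u^\e$ and from \eqref{K1}.

Let $\alpha<1$. By \eqref{dyn}, the identity \eqref{rep} holds if $X_0$ has a density in $L^2$. Since solutions exist for all such densities, $|u|\le\|f\|_\infty/\kappa$ almost everywhere. Then $Lu$ is bounded too, and by Lemma~\ref{cont} we may take $u$ continuous. If $X_0$ has an arbitrary density $\ell$, we obtain \eqref{rep} by conditioning on $\{\ell(X_0)\le n\}$ and letting $n\to\infty$.

For a general solution, let $\tau$ be an independent exponential variable of mean one. The process $X_{\tau/n+\cdot}$ is a solution, and its initial law $nU_n$ has a density by \eqref{K1}. Hence
$$\E\int_0^\infty e^{-\kappa t}f(X_{\tau/n+t})\td t=\E\,u(X_{\tau/n}).$$
By right-continuity, \eqref{rep} follows as $n\to\infty$.

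The function $u$ does not depend on the solution. By \eqref{rep}, uniqueness of Laplace transforms and right-continuity, the initial law determines the one-dimensional distributions. Section~\ref{sec:premp}(b) completes the proof.
\end{proof}

\end{document}
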